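\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Global existence and asymptotic stability near linear profiles for the inviscid Surface Quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the inviscid Surface Quasi-geostrophic equation (SQG) in $\R^2$ close to a steady state with constant gradient, a problem also known as the dispersive SQG equation. We prove that every small, smooth and localized perturbation gives a solution that stays smooth for all time, decays at the linear rate $t^{-1/2}$ and scatters. No symmetry or moment condition is required. As a consequence, any smooth localized datum, however large, has a global solution if the background gradient is strong enough. To our knowledge, perturbations of size $\eps$ had previously been controlled only up to times of order $\eps^{-2}$.
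\end{abstract}

\section{Introduction}

The generalized Surface Quasi-geostrophic equations describe a scalar $w(x,t)$, $x\in\R^2$, carried by the incompressible flow that it generates:
\begin{equation}\label{gSQG}
\partial_t w+v\cdot\nabla w=0,\qquad v=\nabla^\perp\Lambda^{-1+\gamma}w .
\end{equation}
Here $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The value $\gamma=-1$ gives the 2D Euler equations. This paper concerns $\gamma=0$, the SQG equation, for which the central question since the work of Constantin, Majda and Tabak \cite{CMT} has been which smooth solutions remain smooth.

For $\gamma\in(-1,1)$, data in $H^s$ with $s>2+\gamma$ have local solutions \cite{CCCGW}, and there are strong ill-posedness results below this exponent \cite{CLM}. Smooth data can create small scales exponentially fast \cite{HK}, and for the related porous media equation they can blow up in finite time \cite{Dai,Zheng}. Much less is known in the direction of global existence. There are smooth solutions that rotate or travel without changing shape \cite{CCG,GS}. In the class of piecewise constant solutions, small perturbations of a straight front are global \cite{CGI,HSZ}. None of these results provides an open set of smooth data with global solutions.

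If a solution has a nonzero gradient, its small-scale perturbations behave as dispersive waves. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} made such waves focus on a radial background, and in this way proved strong ill-posedness in $C^{k,\beta}$ for $\gamma\in(0,1)$. We ask whether the same dispersion can keep a solution smooth forever. Write
\[
w=x_2+\theta,\qquad R_j=\partial_j\Lambda^{-1}.
\]
With the usual convention that the linear profile is at rest, SQG becomes
\begin{equation}\label{main}
\partial_t\theta+R_1\theta+v\cdot\nabla\theta=0,\qquad v=v(\theta):=(-R_2\theta,R_1\theta).
\end{equation}

Elgindi and Widmayer \cite{EW} showed that the linear flow of (\ref{main}) decays like $t^{-1/2}$, that this rate is sharp, and that solutions of size $\eps$ live for a time of order $\eps^{-4/3}$. Jurja and Widmayer \cite{JW} reached the time $\eps^{-2}$, which is the best result that we know of. It is also the limit of the standard energy inequality, because $\int_0^t\|\nabla v\|_{L^\infty}\approx\eps\sqrt t$ already for linear solutions. Global results are available for the $\beta$-plane equation, which is the case $\gamma=-1$ (Pusateri and Widmayer \cite{PW}), and for axisymmetric rotating 3D Euler flows (Guo, Pausader and Widmayer \cite{GPW}). In both of these problems the linear decay is $t^{-1}$.

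\subsection{Main results}

Fix $n=10^5$ and $m=n/2$. We have not tried to make these numbers small. We measure the initial data in the norm
\[
\|\theta_0\|_{\mathcal H}:=\sum_{|\beta|\le n}\|\jb{x}^{n+1}\partial^\beta\theta_0\|_{L^2(\R^2)},\qquad \jb{x}=(1+|x|^2)^{1/2}.
\]

\begin{theorem}[Global existence and scattering]\label{thm1}
There are $\eps_0,C>0$ with the following property. If $\eps:=\|\theta_0\|_{\mathcal H}\le\eps_0$, then (\ref{main}) has a unique solution $\theta\in C([0,\infty);H^n)$ with $\theta(0)=\theta_0$. For all $t\ge0$,
\[
\|\theta(t)\|_{H^n}\le C\eps(1+t)^{C\eps},\qquad \|\theta(t)\|_{H^m}\le C\eps,\qquad
\|\theta(t)\|_{C^m}+\|v(t)\|_{C^m}\le \frac{C\eps}{(1+t)^{1/2}} .
\]
Moreover, there is $\theta_\infty\in H^m$ such that
\[
\|\theta(t)-e^{-tR_1}\theta_\infty\|_{H^m}\le C\eps(1+t)^{-3/100}.
\]
\end{theorem}

\begin{theorem}[Large data]\label{thm2}
Let $\theta_0$ be any Schwartz function and let $\lambda>\|\theta_0\|_{\mathcal H}/\eps_0$. Then the solution $w=\lambda x_2+\theta$ of SQG with $\theta(0)=\theta_0$ is smooth for all $t\ge0$, and
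\[
\|w(t)-\lambda x_2\|_{C^m}\le C\|\theta_0\|_{\mathcal H}\,(1+\lambda t)^{-1/2}.
\]
\end{theorem}

\begin{remark}
Both results also hold for negative times, since $\theta(-x_1,x_2,-t)$ is again a solution. The proof uses that the dispersion relation is homogeneous of degree zero, so it does not cover $\gamma\neq0$. It does not cover the Boussinesq system of \cite{EW,JW} either, whose two branches of waves have additional resonances at high frequency.
\end{remark}

\subsection{Strategy of the proof}

The dispersion relation is $\omega(\xi)=\xi_1/|\xi|$. Consider the part of a localized linear solution with $|\xi|\approx1$ and $|\xi_2|\approx\sigma$, where $T^{-1/2}\le\sigma\le1$. At times $t\approx T$ it has size $1/(T\sigma)$ and lives in the strip $|x_1|\lesssim T\sigma^2$. Thus the slowly decaying waves have two special features: they are confined to narrow strips, and they oscillate in time with frequency close to $\pm1$. The proof has two main steps.

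The first step is a trilinear estimate (Theorem \ref{tri}). Roughly, if $h$ is a localized solution of size $\eps$, and $g,g'$ are approximate solutions on which we assume no localization at all, then
\[
\Big|\int_T^{2T}\!\!\int h\,g\,g'\,dx\,dt\Big|\lesssim\eps\,\|g\|_{L^\infty L^2}\|g'\|_{L^\infty L^2}.
\]
This gains a factor $T^{1/2}$ over H\"older's inequality, so the energy estimates close as if the decay were $t^{-1}$. To prove it, suppose that $h$ is a slowly decaying wave. If $g$ and $g'$ have much higher frequency than $h$, or if both also have $|\omega|$ near $1$, the three waves are not resonant and we integrate by parts in time. Otherwise at least one of $g,g'$ crosses the strip quickly. A local smoothing estimate then bounds the contribution of each $\sigma$ by $\sigma^{1/5}$, which is summable.

The second step is to show that the solution remains localized. The scaling field $S=x\cdot\nabla$ comes from a symmetry of the equation, but the rotation field $\Omega$ does not. We use instead $\Gamma=\Lambda\Omega-t\partial_2$, which commutes with the linear flow. Applied to the nonlinearity, it seems to produce errors with coefficients of size $t$ and $|x|$. An algebraic identity (Lemma \ref{alg}) rewrites all of them in terms of $S$, with constant coefficients. The trilinear estimate then controls $\Gamma\theta$ as well.

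Several tools come from earlier work. The use of $S$ together with a limited amount of angular regularity follows \cite{GHPW,GPW,JW}, and the null structure of the nonlinearity of (\ref{main}) is also exploited in \cite{JW}. We use vector fields as in \cite{Kl}, and normal forms \cite{Sh} inside the energy estimate as in \cite{HITW}. Lemma \ref{kato} is the one-dimensional smoothing argument of \cite{KPV}. Vector fields were combined with local energy decay for wave equations in \cite{KSS}.

\subsection{Outline of the paper}

Section 2 fixes the notation and collects the algebraic properties of the nonlinearity. Section 3 contains the smoothing and decay estimates. In Section 4 we prove the trilinear estimate and deduce an energy inequality. The main theorems are proved in Section 5.

\section{Preliminaries and notation}

We take the initial time to be $t=1$. We fix
\[
\kappa=10^{-2},\qquad\delta=10^{-3}.
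\]
Throughout, $T\ge1$ is a power of $2$ and $I=[T,T']$ with $T'\le2T$. Space-time norms such as $L^pL^2$ are taken over $I\times\R^2$. Implicit constants never depend on $T$ or $T'$.

\subsection{Vector fields}

We set
\[
L=\partial_t+R_1,\qquad S=x\cdot\nabla,\qquad\Omega=x_1\partial_2-x_2\partial_1,
\]
\[
J=e^{-tR_1}\Omega e^{tR_1}=\Omega-tR_2,\qquad\Gamma=\Lambda J=\Lambda\Omega-t\partial_2 .
\]
We write $Z^a$ for a word of length $|a|$ in the fields $\partial_1,\partial_2,S$, and
\[
\|f\|_k:=\sum_{|a|\le k}\|Z^af\|_{L^2}.
\]
The operators $Z^a$, $J$ and $\Gamma$ commute with $L$. The $Z^a$ commute with Fourier multipliers that are homogeneous of degree zero, and $J$ commutes with $S$ and with radial multipliers. We also have
\begin{equation}\label{comm}
S\Lambda^{-1}=\Lambda^{-1}(S+1),\qquad[S,\Gamma]=-\Gamma,\qquad[\nabla,\Gamma]=-\nabla^\perp\Lambda .
\end{equation}
In particular $\|\Gamma f\|_k$ and $\sum_{|a|\le k}\|\Gamma Z^af\|_{L^2}$ are comparable up to an error $O(\|f\|_{k+1})$.

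Each of the three fields is skew-adjoint up to an additive constant, so $\|f\|_k^2\lesssim\|f\|_{k-1}\|f\|_{k+1}$. It follows that
\begin{equation}\label{interp}
\|f\|_k\lesssim\|f\|_{k_0}^{1-\eta}\|f\|_{k_1}^{\eta}\qquad\text{if }k=(1-\eta)k_0+\eta k_1,\quad 0\le\eta\le1 .
\end{equation}

\subsection{Other notation}

Let $\chi$ be smooth and even, with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_{\le N}$ have symbol $\chi(|\xi|/N)$, and put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. Sums over $N$ are dyadic. A \emph{multiplier of order zero} is an operator $q(D)$ with $|\partial^\beta q(\xi)|\lesssim_\beta|\xi|^{-|\beta|}$.

We use polar coordinates $\xi=\rho e_\alpha$, $e_\alpha=(\cos\alpha,\sin\alpha)$, and define
\[
[f]:=\sup_\alpha\Big(\int_0^\infty|\hat f(\rho e_\alpha)|^2\rho\,d\rho\Big)^{1/2}.
\]
Note that $[e^{tR_1}f]=[f]$. Since $\widehat{\Omega f}=\partial_\alpha\hat f$, the Sobolev inequality on the circle gives
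\begin{equation}\label{ang}
[f]^2\lesssim\|f\|_{L^2}\big(\|f\|_{L^2}+\|\Omega f\|_{L^2}\big).
\end{equation}

Localization at time $t$ is measured by
\begin{align*}
\|h\|_{W(t)}:={}&\|h\|_8+t\|Lh\|_8+t^{-\kappa/2}\|\Gamma h\|_7+t^{(1-\kappa)/2}\|\Gamma Lh\|_7\\
&+\sup_N N^{1/2}\jb{N}^5\sum_{j\le2}[S^jP_Nh],
\end{align*}
and $\|h\|_W:=\sup_{t\in I}\|h\|_{W(t)}$. By (\ref{comm}), $\|R_jh\|_W\lesssim\|h\|_W$. For a single frequency we use
\[
A(h):=\sup_{t\in I}\Big(\sum_{j\le2}\big([S^jh]+T^{-\kappa}\|JS^jh\|_{L^2}\big)+T^{1/2-\kappa}\|LJh\|_{L^2}+T\|Lh\|_{L^2}\Big).
\]
We have $N\|JP_Nf\|_{L^2}\approx\|P_N\Gamma f\|_{L^2}$, and there are $O(T^{\kappa/2})$ dyadic numbers in $[1/T,1]$. Therefore
\begin{equation}\label{sumA}
\sum_{N>1/T}N\jb{N}^4A(P_Nh)\lesssim\|h\|_W,\qquad\sum_{N\le1/T}\|P_Nh\|_{L^\infty}\lesssim T^{-1}\|h\|_W ,
\end{equation}
where the second bound is Bernstein's inequality.

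\subsection{The nonlinearity}

Let $\{f,g\}=\nabla^\perp f\cdot\nabla g$ and
\begin{equation}\label{Nform}
\cN(f,g):=\{\Lambda^{-1}f,g\}=\operatorname{div}\big(g\,v(f)\big)=-R_2f\,\partial_1g+R_1f\,R_2\Lambda g .
\end{equation}
Equation (\ref{main}) reads $L\theta=-\cN(\theta,\theta)$. We have $S\cN(f,g)=\cN(Sf,g)+\cN(f,Sg)-\cN(f,g)$, and so, with constants $C^a_{bc}$,
\begin{equation}\label{Zeq}
(L+v\cdot\nabla)Z^a\theta=\sum_{|b|+|c|\le|a|,\ |c|<|a|}C^a_{bc}\,\cN(Z^b\theta,Z^c\theta).
\end{equation}

\begin{lemma}\label{alg}
Let $\psi=\Lambda^{-1}f$. Then
\begin{equation}\label{null}
|x|\,|\cN(f,g)|\le|S\psi||\nabla g|+|\nabla\psi||Sg|
\end{equation}
and
\begin{equation}\label{Leib}
\Gamma\cN(f,g)=\cN(\Gamma f,g)+\cN(f,\Gamma g)+Q(f,g).
\end{equation}
Both $Q(f,g)$ and $\Lambda\Omega\cN(f,g)$ are linear combinations, with constant coefficients, of terms
\begin{equation}\label{terms}
M_0\big(M_1Z^bf\cdot M_2Z^cg\big)\quad\text{and}\quad M_0\big(S\psi\cdot M_2Z^cg\big),\qquad|b|,|c|\le3,
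\end{equation}
where each $M_i$ is a (possibly empty) product of Riesz transforms.
\end{lemma}

\begin{proof}
The bound (\ref{null}) follows from $|x|^2\{\psi,g\}=S\psi\,\Omega g-\Omega\psi\,Sg$. A direct computation gives $\nabla^\perp\Omega F=\nabla SF-x\Delta F$ for any $F$. Hence
\begin{equation}\label{key}
\{\Omega F,G\}=\nabla SF\cdot\nabla G-\Delta F\,SG .
\end{equation}
Since $\Omega\{\psi,g\}=\{\Omega\psi,g\}-\{\Omega g,\psi\}$, we obtain
\[
\Omega\cN(f,g)=\nabla S\psi\cdot\nabla g-\Delta\psi\,Sg-\nabla Sg\cdot\nabla\psi+\Delta g\,S\psi .
\]
In $\Gamma\cN=\Lambda\Omega\cN-t\partial_2\cN$ we distribute $\partial_2$ over the two arguments, and then substitute $-t\partial_2=\Gamma-\Omega\Lambda$ in each of them. This gives (\ref{Leib}) with
\begin{align*}
Q(f,g)&=\Lambda\Omega\cN(f,g)-\{\Omega f,g\}+\{\Omega\Lambda g,\psi\}\\
&=\Lambda\Omega\cN(f,g)-\nabla Sf\cdot\nabla g+\Delta f\,Sg+\nabla S\Lambda g\cdot\nabla\psi-\Delta\Lambda g\,S\psi ,
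\end{align*}
where we used (\ref{key}) again. To reach the form (\ref{terms}), write $\Lambda=-R_1\partial_1-R_2\partial_2$, apply the product rule, and use $\partial_j\psi=R_jf$ and $\partial_jS\psi=R_j(S+1)f$.
\end{proof}

\section{Bounds for the linear evolution}

The horizontal group velocity is
\[
c(\xi):=\partial_{\xi_1}\omega(\xi)=\frac{\xi_2^2}{|\xi|^3}\ge0 .
\]
A \emph{cut-off with transit time} $\tau>0$ is an operator
\[
\cO=1_{\{|x_1|\le\ell\}}\,b(D),
\]
where $\ell>0$ and $b$ is a measurable function with $|b|\le1$ that vanishes outside $\{c(\xi)\ge\ell/\tau\}$.

\begin{lemma}\label{kato}
If $\cO$ has transit time $\tau$, then $\|\cO\|_{L^2\to L^2}\lesssim\min(1,\tau^{1/2})$ and
\[
\|\cO e^{-tR_1}f\|_{L^p(\R;L^2)}\lesssim\tau^{1/p}\|f\|_{L^2},\qquad2\le p\le\infty .
\]
\end{lemma}

\begin{proof}
Fix $x_1$ and $\xi_2\ne0$. The map $\xi_1\mapsto\omega(\xi)$ is an increasing bijection from $\R$ to $(-1,1)$. Changing variables and using Plancherel's theorem in $t$,
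\[
\int_\R\Big|\int e^{ix_1\xi_1-it\omega(\xi)}b\hat f\,d\xi_1\Big|^2dt=2\pi\int\frac{|b\hat f|^2}{c(\xi)}\,d\xi_1\le\frac{2\pi\tau}{\ell}\int|\hat f|^2d\xi_1 .
\]
Integration in $\xi_2$ and over $|x_1|\le\ell$ gives the case $p=2$. The case $p=\infty$ is trivial, and the others follow by interpolation. Finally, $\int c\,d\xi_1=2$, so $b(\cdot,\xi_2)$ is supported in a set of measure at most $2\tau/\ell$. The Cauchy--Schwarz inequality in $\xi_1$ then gives $\|\cO\|_{L^2\to L^2}\lesssim\tau^{1/2}$.
\end{proof}

Next we decompose in angle. Let $\sigma_0$ be the largest dyadic number with $\sigma_0\le T^{-1/2}$. We write $h=\sum_{\sigma_0\le\sigma\le1}h_\sigma$, with $\sigma$ dyadic, where
\[
\widehat{h_{\sigma_0}}=\chi\Big(\frac{\sin\alpha}{\sigma_0}\Big)\hat h,\qquad
\widehat{h_\sigma}=\Big(\chi\Big(\frac{\sin\alpha}{\sigma}\Big)-\chi\Big(\frac{2\sin\alpha}{\sigma}\Big)\Big)\hat h\quad\text{for }\sigma>\sigma_0 .
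\]

\begin{lemma}\label{decay}
Suppose that $\hat h$ is supported in $\{N/2\le|\xi|\le2N\}$. For $t\in I$,
\begin{align}
|h_\sigma(x,t)|&\lesssim NA(h)\min\Big(\frac{\sigma}{\jb{Nx_1}},\ \frac1{T\sigma}+\frac{T^{\kappa-1}}{(\sigma\jb{Nx_1})^{1/2}}\Big),\label{point}\\
\sum_\sigma\|h_\sigma(t)\|_{L^\infty}&\lesssim NA(h)\,T^{-1/2},\qquad\|R_2h(t)\|_{L^\infty}\lesssim NA(h)\,T^{\kappa-1}.\label{sup}
\end{align}
Moreover,
\begin{equation}\label{L1}
\int_I\|h_\sigma(t)\|_{L^\infty}dt\lesssim NA(h)\qquad\text{if }\sigma>1/16 .
\end{equation}
\end{lemma}

\begin{proof}
The rescaling $h\mapsto N^{-1}h(\cdot/N)$ preserves $A(h)$, so we may assume $N=1$ and $A(h)=1$. If $\hat F$ is supported in $\{1/2\le|\xi|\le2\}$, two integrations by parts in $\rho$ give
\begin{equation}\label{radial}
|F(x)|+|\nabla F(x)|\lesssim\int\jb{x\cdot e_\alpha}^{-2}\sum_{j\le2}\|\widehat{S^jF}(\rho e_\alpha)\|_{L^2_\rho}\,d\alpha .
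\end{equation}
The weight satisfies
\begin{equation}\label{weight}
\int_0^{2\pi}\jb{x\cdot e_\alpha}^{-2}d\alpha\lesssim\frac1{\jb x},\qquad
\int_{|\sin\alpha|\le2\sigma}\jb{x\cdot e_\alpha}^{-2}d\alpha\lesssim\frac{\sigma}{\jb{x_1}} .
\end{equation}
The first bound is elementary. The second is trivial when $|x_1|\le1$, and follows from the first when $1\le|x_1|\le20\sigma|x|$. In the remaining case $\sigma<1/20$ and $|x\cdot e_\alpha|\ge|x_1|/2$ on the domain of integration.

Together, (\ref{radial}) and (\ref{weight}) give the first bound in (\ref{point}). For $\sigma=\sigma_0$ this implies the second one, because $\sigma_0\le1/(T\sigma_0)$.

Let $\sigma>\sigma_0$ and put $F=R_2^{-1}h_\sigma=q(D)h$. The symbol $q$ depends only on $\alpha$, is supported where $\sigma/2\le|\sin\alpha|\le2\sigma$, and satisfies $|q|\lesssim\sigma^{-1}$ and $|\partial_\alpha q|\lesssim\sigma^{-2}$. By the definition of $J$,
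\[
t\,h_\sigma=\Omega F-JF=\Omega F-(\partial_\alpha q)(D)h-G,\qquad G:=q(D)Jh .
\]
By (\ref{radial}) and (\ref{weight}), both $|\Omega F|\le|x||\nabla F|$ and $|(\partial_\alpha q)(D)h|$ are $O(\sigma^{-1})$. Using also the Cauchy--Schwarz inequality in $\alpha$,
\begin{equation}\label{Gbound}
|G(x)|\lesssim\sigma^{-1}T^\kappa\big(\sigma/\jb{x_1}\big)^{1/2}.
\end{equation}
This proves (\ref{point}). Summing over $\sigma$ gives $\sum_\sigma\|h_\sigma\|_{L^\infty}\lesssim T^{-1/2}+T^{\kappa-3/4}$. The second bound in (\ref{sup}) follows from $tR_2h=\Omega h-Jh$, since $|\Omega h|\lesssim1$ and $|Jh|\lesssim T^\kappa$.

The estimate (\ref{L1}) is trivial if $\sigma_0>1/16$, since then $T\lesssim1$. Otherwise it is enough to show that $\int_I\|G\|_{L^\infty}dt\lesssim T$ when $\sigma>1/16$. Let $\ell=T^{2\kappa}$. For $|x_1|\ge\ell$ we have $|G|\lesssim1$ by (\ref{Gbound}). Inside the strip we use
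\[
\|G\|_{L^\infty(|x_1|\le\ell)}\lesssim\sum_{|\beta|\le2}\|\partial^\beta q(D)Jh\|_{L^2(|x_1|\le2\ell)} .
\]
Up to constants, the right side involves cut-offs with transit time $O(\ell)$ applied to $Jh$. On an interval $I'\subset I$ of length at most $T^{1/2}$ we have $\|LJh\|_{L^1(I';L^2)}\le T^\kappa$. By Duhamel's formula and Lemma \ref{kato}, the right side therefore has $L^2(I')$ norm $O(\ell^{1/2}T^\kappa)$. Its $L^1(I')$ norm is then $O(T^{1/4+2\kappa})$. Since $I$ is covered by $O(T^{1/2})$ such intervals, (\ref{L1}) follows.
\end{proof}

\begin{lemma}\label{conseq}
For $t\in I$ we have
\[
\sum_N\jb N\|P_Nh\|_{L^\infty}\lesssim T^{-1/2}\|h\|_W,\qquad\|R_2h\|_{L^\infty}\lesssim T^{\kappa-1}\|h\|_W,
\]
\[
\sum_{N>T^{-1/8}}\|P_Nh\|_{L^2(|x|\le T^{3/4})}\lesssim T^{\kappa-1/16}\|h\|_W .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from (\ref{sup}) and (\ref{sumA}). For the third one, note that
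\[
\int_\R\min\Big(\frac\sigma{|y|},\frac{T^{\kappa-1}}\sigma\Big)^2dy\lesssim T^{\kappa-1},
\]
and that there are $O(T^{\kappa/2})$ values of $\sigma$. Hence (\ref{point}) gives
\[
\|P_Nh\|_{L^2(|x_2|\le T^{3/4})}\lesssim NA(P_Nh)\,N^{-1/2}\,T^{\kappa-1/8}.
\]
We conclude using $N^{-1/2}\le T^{1/16}$ and (\ref{sumA}).
\end{proof}

\section{Bounds for the quadratic interactions}

In this section $v$ is a real divergence-free vector field on $I\times\R^2$ with $\|v\|_W\le1$. For $g\in C(I;H^1)$ with $\partial_tg\in L^1L^2$ we define
\[
\|g\|_Y:=\|g\|_{L^\infty L^2}+T^{-1/2}\|(L+v\cdot\nabla)g\|_{L^1L^2}+\sup_{\cO}\tau^{-2/5}\|\cO\jb D^{-2}g\|_{L^{5/2}L^2}.
\]
The supremum runs over all cut-offs, and $\tau$ denotes the transit time of $\cO$. It is finite, because $\tau^{-2/5}\|\cO\|_{L^2\to L^2}\lesssim1$. The exponent $5/2$ is chosen strictly between $2$ and $3$. The upper restriction is needed in Theorem \ref{tri} and the lower one in Lemma \ref{energy}.

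\begin{lemma}\label{mult}
If $M$ is a multiplier of order zero, then $\|Mg\|_Y\lesssim\|g\|_Y$. Moreover, $\|e^{sR_1}g\|_Y\lesssim\jb s\|g\|_Y$ for $s\in\R$.
\end{lemma}

\begin{proof}
Bounded multipliers act boundedly on the first and third terms of the norm, and they commute with $L$. By Lemma \ref{conseq}, the first claim follows if we show that
\[
\|[M,P_Nv\cdot\nabla]g\|_{L^2}\lesssim N\|P_Nv\|_{L^\infty}\|g\|_{L^2}.
\]
For $P_{\le16N}g$ we bound the two terms of the commutator separately. For $P_{N'}g$ with $N'>16N$ we may localize the symbol of $M$ to $|\xi|\approx N'$. Its kernel then has first absolute moment $O(1/N')$, so this piece is bounded by $C\|\nabla P_Nv\|_{L^\infty}\|P_{N'}g\|_{L^2}$. These pieces have frequency $\approx N'$, so they are almost orthogonal. The second claim follows from the bound for $M=R_1$ and the formula
\[
[e^{sR_1},v\cdot\nabla]=\int_0^se^{(s-s')R_1}[R_1,v\cdot\nabla]e^{s'R_1}ds'.\qedhere
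\]
\end{proof}

\begin{lemma}\label{nonres}
Suppose that $\hat h$ is supported in $\{N/2\le|\xi|\le2N\}$, and that on $I$
\[
\|h\|_{L^\infty}\le BT^{-1/2},\qquad\|Lh\|_{L^\infty}\le BT^{-1}.
\]
Suppose also that $\Phi:=\omega(\xi)+\omega(\zeta)+\omega(\zeta')$ satisfies $|\Phi|\ge1/4$ whenever $\xi+\zeta+\zeta'=0$ and $\xi,\zeta,\zeta'$ lie in the supports of $\hat h,\hat g,\hat g'$ respectively. Then
\[
\Big|\int_I\int hgg'\,dx\,dt\Big|\lesssim\jb NB\,\|g\|_Y\|g'\|_Y .
\]
\end{lemma}

\begin{proof}
Choose a Schwartz function $k$ with $\int k(s)e^{is\Phi}ds=-1/(i\Phi)$ for $1/4\le|\Phi|\le3$. Let $H=e^{sR_1}h$, $G=e^{sR_1}g$, $G'=e^{sR_1}g'$ and $\Pi(s,t)=\int HGG'dx$. Since $R_1$ has symbol $i\omega$, the choice of $k$ gives
\[
\int hgg'\,dx=-\int k(s)\,\partial_s\Pi(s,t)\,ds .
\]
Write $\mathcal L=L+v\cdot\nabla$. Since $v$ is divergence-free,
\[
(\partial_t+\partial_s)\Pi=\int\big((\mathcal LH)GG'+H(\mathcal LG)G'+HG(\mathcal LG')\big)dx .
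\]
On frequencies $\approx N$, the kernel of $e^{sR_1}$ has $L^1$ norm $O(\jb s^3)$. Together with $\|v\|_{L^\infty}\lesssim T^{-1/2}$, this gives
\[
\|H\|_{L^\infty}\lesssim\jb s^3BT^{-1/2},\qquad\|\mathcal LH\|_{L^\infty}\lesssim\jb s^3\jb NBT^{-1}.
\]
By Lemma \ref{mult}, $\|\mathcal LG\|_{L^1L^2}\lesssim\jb sT^{1/2}\|g\|_Y$, and likewise for $G'$. The integral of $\partial_t\Pi$ over $I$ is bounded by $2\sup_I|\Pi|$. Hence
\[
\Big|\int_I\partial_s\Pi\,dt\Big|\lesssim\jb s^4\jb NB\,\|g\|_Y\|g'\|_Y ,
\]
and it remains to integrate against $k$.
\end{proof}

We can now prove the main estimate of the paper.

\begin{theorem}\label{tri}
We have
\[
\Big|\int_I\int h\,g\,g'\,dx\,dt\Big|\lesssim\|h\|_W\|g\|_Y\|g'\|_Y .
\]
\end{theorem}

\begin{proof}
Assume $\|g\|_Y=\|g'\|_Y=1$. By (\ref{sumA}), the frequencies $N\le1/T$ of $h$ are handled by H\"older's inequality. Also by (\ref{sumA}), it is then enough to take $h$ of frequency $N$ with $NA(h)=1$, and to bound the integral by $C\jb N^4$.

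The pieces $h_\sigma$ with $\sigma>1/16$ are covered by (\ref{L1}). Let $h^\flat=\sum_{\sigma\le1/16}h_\sigma$. On its Fourier support $|\sin\alpha|\le1/8$, so $|\omega|\ge0.99$. By (\ref{sup}) and Bernstein's inequality, $h^\flat$ satisfies the size assumptions of Lemma \ref{nonres} with $B\lesssim1$.

\medskip
\emph{Non-resonant terms.} If $|\xi|\le2N$ and $|\zeta|\ge64N$, then
\[
|\omega(\zeta)+\omega(-\xi-\zeta)|=|\omega(\zeta)-\omega(\zeta+\xi)|\le1/31 .
\]
Thus Lemmas \ref{mult} and \ref{nonres} bound the contribution of $P_{>64N}g$. In what remains we may replace $g$ by $P_{\le64N}g$ and $g'$ by $P_{\le256N}g'$.

Using smooth angular multipliers, split $g=g^\flat+g^\sharp$, where $|\omega|\ge0.7$ on the Fourier support of $g^\flat$ and $|\omega|\le0.8$ on that of $g^\sharp$. Split $g'$ in the same way. For the triple $h^\flat,g^\flat,g'^\flat$, every choice of signs gives $|\Phi|\ge0.4$, so Lemma \ref{nonres} applies again.

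\medskip
\emph{The remaining terms.} By symmetry, we may now assume that $g$ and $g'$ have frequencies $O(N)$, and that
\begin{equation}\label{steep}
|\zeta_2'|\ge0.6\,|\zeta'|\quad\text{on the support of }\hat g' .
\end{equation}
Fix $\sigma\in[\sigma_0,1/16]$. We claim that
\begin{equation}\label{claim}
\Big|\int_I\int h_\sigma\,g\,g'\,dx\,dt\Big|\lesssim\jb N^4\sigma^{1/5}.
\end{equation}
The theorem follows by summing over $\sigma$.

Write $g=\sum_\mu g^\mu$, where $\mu$ is dyadic and $\sigma\le\mu\lesssim1$. Here $g^\sigma$ is the Fourier restriction of $g$ to $|\zeta_2|\le\sigma N$, and for $\mu>\sigma$, $g^\mu$ is the restriction to $\mu N/2<|\zeta_2|\le\mu N$. On the Fourier support of $h_\sigma$ we have $|\xi_2|\le4\sigma N$. Hence, by (\ref{steep}), only frequencies $|\zeta'|\le9\mu N$ contribute to $\int h_\sigma g^\mu g'dx$. Let $g'^\mu$ be the restriction of $g'$ to those frequencies.

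On the Fourier support of $g'^\mu$ we have $c\gtrsim1/(\mu N)$. On that of $g^\mu$, for $\mu>\sigma$, we have $c\gtrsim\mu^2/N$. For the strip $N|x_1|\le X$, the corresponding transit times are therefore $O(X\mu)$ and $O(X/\mu^2)$. We also have the trivial bound $\|g^\mu\|_{L^{5/2}L^2}\lesssim T^{2/5}$ for every $\mu$. Put $y=X/T$. H\"older's inequality and the definition of $Y$ give
\begin{align}
\sum_\mu\int_I\int_{N|x_1|\le X}|g^\mu||g'^\mu|
&\lesssim\jb N^4\,T\Big((y\sigma)^{2/5}+\sum_{\mu>\sigma}\big(y\mu\min(1,y/\mu^2)\big)^{2/5}\Big)\nonumber\\
&\lesssim\jb N^4\,T\big((y\sigma)^{2/5}+y^{3/5}\big).\label{strip}
\end{align}

Now divide the plane into the regions $X/2\le\jb{Nx_1}<X$, with $X\ge2$ dyadic. By (\ref{point}), on such a region
\[
T|h_\sigma|\lesssim\min\Big(\frac\sigma y,\ \frac1\sigma+\frac{T^\kappa}{(\sigma X)^{1/2}}\Big).
\]
We multiply this by (\ref{strip}) and omit the factor $\jb N^4$. The regions with $y\ge\sigma^2$ contribute at most a constant times
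\[
\sum_{y\ge\sigma^2}\frac\sigma y\,y^{3/5}\lesssim\sigma^{1/5}.
\]
The regions with $y<\sigma^2$ contribute at most a constant times
\[
\sum_{y<\sigma^2}\frac{(y\sigma)^{2/5}}{\sigma}+\sum_{X\ge2}T^{\kappa-2/5}(\sigma X)^{-1/10}\lesssim\sigma^{1/5}+T^{\kappa-2/5}\sigma^{-1/10}\lesssim\sigma^{1/5},
\]
where we used $\sigma\gtrsim T^{-1/2}$. This proves (\ref{claim}).
\end{proof}

To turn this into an energy inequality we need the Christ--Kiselev lemma \cite{CK}, in the following form. If an operator $\varphi\mapsto\int_IK(t,s)\varphi(s)\,ds$, with a bounded and strongly continuous kernel $K(t,s):L^2\to L^2$, is bounded from $L^pL^2$ to $L^rL^2$ and $1\le p<r\le\infty$, then so are its truncations to $s<t$ and to $s>t$. Their norms exceed the original one by at most a factor depending on $p$ and $r$.

\begin{lemma}\label{energy}
Suppose that $\|v\|_W$ is smaller than a suitable absolute constant, and that the real function $F$ satisfies
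\begin{equation}\label{Feq}
(L+v\cdot\nabla)F=\sum_iM_i(h_ig_i)+F_0\quad\text{on }I,
\end{equation}
where the sum is finite and the $M_i$ are multipliers of order zero. Let
\[
\Sigma=\sum_i\|h_i\|_W\|g_i\|_Y+\|F_0\|_{L^1L^2}.
\]
Then
\[
\sup_{t\in I}\|F(t)\|_{L^2}^2\le\|F(T)\|_{L^2}^2+C\Sigma\|F\|_Y,\qquad\|F\|_Y\lesssim\|F(T)\|_{L^2}+\Sigma .
\]
\end{lemma}

\begin{proof}
The operator $R_1+v\cdot\nabla$ is skew-symmetric. So the first inequality follows by multiplying (\ref{Feq}) by $F$ and using Lemma \ref{mult} and Theorem \ref{tri} on $[T,t]$. The second term in $\|F\|_Y$ is $O(\Sigma)$ by Lemma \ref{conseq}.

For the third term, write $v\cdot\nabla F=\operatorname{div}(vF)$ and apply Duhamel's formula to $\jb D^{-2}F$. By Lemma \ref{kato}, the contributions of $F(T)$ and $F_0$ are $O(\|F(T)\|_{L^2}+\Sigma)$. All the other contributions have the form
\[
U(t)=\int_T^te^{-(t-s)R_1}q(D)(hg)(s)\,ds,\qquad|q(\xi)|\lesssim\jb\xi^{-1},
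\]
with $(h,g)=(h_i,g_i)$ or $(v_j,F)$. Let $\cO$ have transit time $\tau$ and let $\|\varphi\|_{L^{5/3}L^2}=1$. Then
\[
\tau^{-2/5}\int_I\langle\cO U,\varphi\rangle\,dt=\int_I\int hg\,\overline{g'}\,dx\,ds,\qquad
g'(s)=\tau^{-2/5}\,\bar q(D)\int_s^{T'}e^{-(s-t)R_1}\cO^*\varphi(t)\,dt .
\]
We check that $\|g'\|_Y\lesssim1$. The dual of Lemma \ref{kato} gives $\|g'\|_{L^\infty H^1}\lesssim1$, and hence $\|v\cdot\nabla g'\|_{L^1L^2}\lesssim T^{1/2}$. Next,
\[
\|Lg'\|_{L^1L^2}\lesssim\tau^{-2/5}\|\cO\|_{L^2\to L^2}\,T^{2/5}\lesssim T^{1/2}.
\]
If the integral defining $g'$ were taken over all of $I$, then $g'$ would be a linear solution of size $O(1)$, and the third term of its norm would be $O(1)$ by Lemma \ref{kato}. Since $5/3<5/2$, the Christ--Kiselev lemma gives the same bound for $g'$ itself.

The norm of $Y$ is invariant under conjugation, so Theorem \ref{tri} yields $\tau^{-2/5}\|\cO U\|_{L^{5/2}L^2}\lesssim\|h\|_W\|g\|_Y$. Altogether,
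\[
\|F\|_Y\lesssim\|F(T)\|_{L^2}+\Sigma+(\Sigma\|F\|_Y)^{1/2}+\|v\|_W\|F\|_Y .
\]
We conclude by Young's inequality and the smallness of $\|v\|_W$.
\end{proof}

\section{Global existence and scattering}

Assume first that $\theta(1)=\theta_0$ is a Schwartz function, and let $\eps=\|\theta_0\|_{\mathcal H}$. The operator $R_1$ is skew-adjoint and commutes with derivatives, so the usual local theory for SQG \cite{CMT} applies to (\ref{main}). It gives a unique solution, continuous in time with values in every $H^k$, which can be continued as long as its $H^3$ norm is bounded.

All the norms used below are finite and continuous in time on the interval of existence. Indeed, for $r>0$ and a rotation $O$, the function $r^{-1}\theta(rOx,t)$ solves (\ref{main}) with $R_1$ replaced by a rotated Riesz transform. Its initial value depends smoothly on $(r,O)$ in every $H^k$. By the energy estimates for difference quotients, so does the solution. Hence $S^j\Omega^l\theta$ is continuous in time with values in every $H^k$. Moreover $\Lambda^{\delta-1}P_{\le1}Z^a\theta$ is continuous in $L^2$, by Duhamel's formula and the divergence form in (\ref{Nform}).

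Define
\[
\mathcal W(t):=\sum_{|a|\le m+3}\|Z^a\theta\|_{W(t)} .
\]
By the above and (\ref{ang}), $\mathcal W$ is continuous and $\mathcal W(1)\lesssim\eps$ when $\eps\le1$.

\begin{lemma}\label{boot}
Let $\eps$ be small enough and let $\eps\le\eps_1\le\eps^{1/2}$. If $\mathcal W\le\eps_1$ on $[1,T_*]$, then on the same interval
\[
\mathcal W(t)\lesssim\eps,\qquad\|\theta(t)\|_n\lesssim\eps\,t^{C\eps_1},\qquad\|L\theta(t)\|_{m+20}\lesssim\eps\,t^{-1-3\kappa},
\]
with constants independent of $\eps$, $\eps_1$ and $T_*$.
\end{lemma}

\begin{proof}
We work on the intervals $I=[T,2T]\cap[1,T_*]$, with $v=v(\theta)$ in the definition of $Y$. Call a \emph{coefficient} any function $MZ^a\theta$, where $|a|\le m+3$ and $M$ is a product of Riesz transforms. Every coefficient $h$, and in particular each component of $v$, satisfies $\|h\|_W\lesssim\eps_1$.

\medskip
\emph{Step 1: the highest norms.} Let $\mathcal F$ be the family of functions
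\[
Z^a\theta,\qquad\Lambda^{\delta-1}P_{\le1}Z^a\theta,\qquad|a|\le n,
\]
and put $E(t)^2=\sum_{F\in\mathcal F}\|F(t)\|_{L^2}^2$ and $\mathcal Y=\sum_{F\in\mathcal F}\|F\|_Y$. We have $E(1)\lesssim\eps$, since $\|\Lambda^{\delta-1}f\|_{L^2}\lesssim\|\jb xf\|_{L^2}$ by Hardy's inequality.

Every $F\in\mathcal F$ satisfies an equation (\ref{Feq}) with $\Sigma\lesssim\eps_1\mathcal Y$. For $F=Z^a\theta$, consider a term $v(Z^b\theta)\cdot\nabla Z^c\theta$ in (\ref{Zeq}). Each factor carries at most $n$ vector fields. One of them is a coefficient, because $\min(|b|,|c|)\le m$, and the other has $Y$ norm $O(\mathcal Y)$.

For $F=\Lambda^{\delta-1}P_{\le1}Z^a\theta$, the function $LF$ is a combination of terms $\Lambda^{\delta-1}P_{\le1}\operatorname{div}\big(Z^c\theta\,v(Z^b\theta)\big)$ with $|b|+|c|\le n$. Since $\nabla\Lambda^{\delta-1}P_{\le1}$ has order zero, both these terms and $v\cdot\nabla F$ are of the required form.

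Lemma \ref{energy} gives $\mathcal Y\lesssim E(T)+\eps_1\mathcal Y$. Thus $\mathcal Y\lesssim E(T)$, and then $\sup_IE\le(1+C\eps_1)E(T)$. Iterating over the dyadic intervals,
\begin{equation}\label{E}
\sup_IE+\mathcal Y\lesssim\eps\,T^{C\eps_1}\le\eps\,T^\delta .
\end{equation}

We record a consequence for $\psi=\Lambda^{-1}Z^b\theta$ with $|b|\le n-1$. We have $S\psi=\Lambda^{-1}(S+1)Z^b\theta$, and $T^{-2\delta}\Lambda^{-\delta}P_{>T^{-2}}$ has order zero uniformly in $T$. So Lemma \ref{mult} and Bernstein's inequality give
\begin{equation}\label{psi}
\|P_{>T^{-2}}S\psi\|_Y\lesssim\eps\,T^{3\delta},\qquad\|P_{\le T^{-2}}S\psi\|_{L^\infty}\lesssim\eps\,T^{3\delta-2}.
\end{equation}

\medskip
\emph{Step 2: the operator $\Gamma$.} Let
\[
E_\Gamma(t)^2=\sum_{|a|\le m}\|\Gamma Z^a\theta(t)\|_{L^2}^2,\qquad\mathcal Y_\Gamma=\sum_{|a|\le m}\|\Gamma Z^a\theta\|_Y .
\]
Let $|a|\le m$ and apply $\Gamma$ to (\ref{Zeq}). By (\ref{Leib}), $(L+v\cdot\nabla)\Gamma Z^a\theta$ is a combination of the terms
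\[
\cN(\Gamma Z^b\theta,Z^c\theta),\qquad\cN(Z^b\theta,\Gamma Z^c\theta),\qquad Q(Z^b\theta,Z^c\theta),
\]
where $|b|+|c|\le|a|$, and $|c|<|a|$ in the second type.

In the first type, $\nabla Z^c\theta$ is a coefficient and $\|v(\Gamma Z^b\theta)\|_Y\lesssim\mathcal Y_\Gamma$. In the second, $v(Z^b\theta)$ is a coefficient, and $\|\nabla\Gamma Z^c\theta\|_Y\lesssim\mathcal Y_\Gamma+\mathcal Y$ by (\ref{comm}). In the third, the second factor in (\ref{terms}) is a coefficient. The first factor is bounded by (\ref{E}) or (\ref{psi}), and the terms containing $P_{\le T^{-2}}S\psi$ are placed in $F_0$.

Thus Lemma \ref{energy} applies with $\Sigma\lesssim\eps_1(\mathcal Y_\Gamma+\eps T^{3\delta})$. It gives $\mathcal Y_\Gamma\lesssim E_\Gamma(T)+\eps T^{3\delta}$, and then
\[
\sup_IE_\Gamma^2\le(1+C\eps_1)E_\Gamma(T)^2+C\eps^2T^{6\delta}.
\]
Since $E_\Gamma(1)\lesssim\eps$ and $\eps_1$ is small, iteration gives $E_\Gamma(t)\lesssim\eps t^{3\delta}$.

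For $|a|\le m-1$ we can also estimate the same terms, together with $v\cdot\nabla\Gamma Z^a\theta$, at a fixed time. Coefficients are $O(\eps_1t^{-1/2})$ in $L^\infty$, so $\|L\Gamma Z^a\theta\|_{L^2}\lesssim\eps t^{3\delta-1/2}$. In the same way $\|L\theta\|_{n-1}\lesssim\eps t^{\delta-1/2}$. Using (\ref{comm}), we conclude that
\begin{equation}\label{Gam}
\|\Gamma\theta\|_{m-1}\lesssim\eps\,t^{3\delta},\qquad\|\Gamma L\theta\|_{m-1}\lesssim\eps\,t^{3\delta-1/2}.
\end{equation}

\medskip
\emph{Step 3: decay of the nonlinearity.} Let $f=Z^b\theta$ and $g=Z^c\theta$ with $|b|,|c|\le m$. By (\ref{null}), (\ref{E}), (\ref{psi}) and Lemma \ref{conseq},
\[
\|\cN(f,g)\|_{L^2(|x|\ge T^{3/4})}\lesssim\eps_1^2\,T^{3\delta-5/4}.
\]
In the ball $|x|\le T^{3/4}$ we use the last expression in (\ref{Nform}). By Lemma \ref{conseq}, $R_2f$ and $R_2\Lambda g$ are $O(\eps_1T^{\kappa-1})$ in $L^\infty$. If $h$ is $\partial_1g$ or $R_1f$, then (\ref{E}) for the frequencies $N\le T^{-1/8}$, and Lemma \ref{conseq} for the others, give
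\[
\|h\|_{L^2(|x|\le T^{3/4})}\lesssim\eps\,T^{\delta-(1-\delta)/8}+\eps_1T^{\kappa-1/16}\lesssim\eps_1T^{\kappa-1/16}.
\]
Since $\eps_1^2\le\eps$ and $1/16>6\kappa$, we obtain
\begin{equation}\label{Ndec}
\|L\theta\|_m\lesssim\eps\,t^{-1-4\kappa}.
\end{equation}

\medskip
\emph{Step 4: interpolation.} We have $\Gamma L\theta=-\Lambda\Omega\cN(\theta,\theta)+t\partial_2\cN(\theta,\theta)$. By Lemma \ref{alg}, the Sobolev inequality and the bound
\[
\|\Lambda^{-1}F\|_{L^\infty}\lesssim\|\Lambda^{\delta-1}P_{\le1}F\|_{L^2}+\|F\|_{H^1},
\]
we get $\|\Gamma L\theta\|_{n-6}\lesssim tE(t)^2$. Since $\Gamma$ and the $Z^a$ commute with $L$, Duhamel's formula yields the rough bounds
\[
\|L\theta\|_{n-6}\lesssim\eps,\qquad\|\Gamma L\theta\|_{n-6}\lesssim\eps\,t^2,\qquad\|\Gamma\theta\|_{n-6}\lesssim\eps\,t^3 .
\]
We combine these with (\ref{Gam}) and (\ref{Ndec}), using (\ref{interp}) with $k_0=m-1$, $k_1=n-6$ and $k=m+20$. Here $\eta=21/(m-5)$, and each exponent of $t$ increases by at most $3\eta<2\delta$. As $5\delta=\kappa/2$, this gives
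\begin{equation}\label{mid}
\|L\theta\|_{m+20}\lesssim\eps\,t^{-1-3\kappa},\qquad\|\Gamma L\theta\|_{m+20}\lesssim\eps\,t^{(\kappa-1)/2},\qquad\|\Gamma\theta\|_{m+20}\lesssim\eps\,t^{\kappa/2}.
\end{equation}
Integrating the first bound, $\|\theta\|_{m+20}\lesssim\eps$. Hence the first four terms of $\|Z^a\theta\|_{W(t)}$ are $O(\eps)$ for $|a|\le m+3$.

\medskip
\emph{Step 5: the angular bound.} Let $F(t)=e^{tR_1}S^jP_NZ^a\theta(t)$, with $j\le2$ and $|a|\le m+3$. Then $\Omega F=e^{tR_1}JS^jP_NZ^a\theta$. By (\ref{mid}), for $t\in I$,
\[
\|F(t)-F(T)\|_{L^2}\lesssim\eps\jb N^{-6}T^{-3\kappa},\qquad\|\Omega F(t)\|_{L^2}\lesssim\eps N^{-1}\jb N^{-6}T^{\kappa/2}.
\]
So (\ref{ang}) gives
\[
[F(t)-F(T)]\lesssim\eps\,(1+N^{-1/2})\jb N^{-6}\,T^{-\kappa}.
\]
The same bound, with $T=1$, holds for $[F(1)]$. Summing over the dyadic intervals, we get $N^{1/2}\jb N^5[F(t)]\lesssim\eps$ on $[1,T_*]$. This controls the last term of $\|Z^a\theta\|_{W(t)}$, and so $\mathcal W\lesssim\eps$. The other two claims are contained in (\ref{E}) and (\ref{mid}).
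\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\theta_0$ be a Schwartz function and take $\eps_1=\eps^{1/2}$. For small $\eps$, Lemma \ref{boot} improves the bound $\mathcal W\le\eps_1$ to $\mathcal W\le C\eps\le\eps_1/2$. By continuity, its conclusions hold on the whole interval of existence. In particular the $H^n$ norm is bounded on bounded intervals, so the solution is global.

Applying the lemma once more with $\eps_1=C\eps$ gives the stated growth in $H^n$. The bound in $H^m$ is part of $\mathcal W\lesssim\eps$, and the decay in $C^m$ follows from Lemma \ref{conseq}. Finally,
\[
\|\partial_t(e^{tR_1}\theta)\|_{H^m}=\|L\theta\|_{H^m}\lesssim\eps\,t^{-1-3\kappa},
\]
which gives scattering at the stated rate. We now shift the initial time back to $0$.

A general $\theta_0$ is a limit in $\mathcal H$ of Schwartz functions. The corresponding solutions are uniformly bounded in $H^n$ on bounded time intervals. By the $L^2$ estimate for differences and interpolation, they converge there in $H^{n-1}$. The limit is a global solution and satisfies all the bounds above. Its uniqueness and its continuity in $H^n$ follow from the local theory.
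\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The perturbation $\theta=w-\lambda x_2$ solves $\partial_t\theta+\lambda R_1\theta+v(\theta)\cdot\nabla\theta=0$. Hence $\lambda^{-1}\theta(x,t/\lambda)$ solves (\ref{main}), with initial norm $\|\theta_0\|_{\mathcal H}/\lambda<\eps_0$, and Theorem \ref{thm1} applies. Smoothness is propagated by the local theory.
\end{proof}

\end{document}
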